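\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\widetilde{\mathrm{Sp}}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
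\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Regular Orbits and Fourier Coefficients]{On Regular Unipotent Orbits and Fourier Coefficients for Automorphic Forms on Metaplectic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A genuine cuspidal representation of $\Mp_{2n}(\BA)$ whose local components are all generic is expected to have a nonzero Fourier coefficient attached to a regular unipotent orbit. For $n=1$ this is equivalent to Waldspurger's theorem on nonvanishing of quadratic twists. We prove it for every $n$ and almost all parameters. The parameters considered are the symplectic Maass cusp forms $\Pi$ on $\GL_{2n}$ over $\BQ$ that are unramified outside a fixed finite set and have a fixed supercuspidal component. They are ordered by level and counted with the harmonic weight $1/L(1,\Pi,\Sym^2)$. Outside a set whose density is bounded by a negative power of the level, the root number is the only obstruction to the existence of quadratic twists with prescribed behavior at the ramified places and nonzero central value. The main tool is an orthogonality relation, obtained from Shalika periods of Poincar\'e series, that remains valid beyond the conductor.
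\end{abstract}

\maketitle

\section{Introduction}

The basic problem about Fourier coefficients of an automorphic representation $\pi$ is to decide which unipotent orbits support them. For $\Sp_{2n}$ and its double cover $\Mp_{2n}$, Ginzburg, Rallis and Soudry (\cite{GRS03}) and Jiang and Liu (\cite{JL15}) found conditions that a maximal such orbit must satisfy. These were extended in \cite{JLS16} and \cite{GGS21}, and upper bounds in terms of Arthur parameters have also been studied in depth (see \cite{J14} and \cite{AC26}). Much less is known in the other direction, where one has to show that a large orbit permitted by all local components does occur globally.

The first test is the regular orbit, with partition $[2n]$. For $\Sp_{2n}$, automorphic descent (\cite{GRS11}) supplies a globally generic member of each generic global packet. For $\Mp_{2n}$, the rational regular orbits are indexed by square classes $d$. The packet of a symplectic cuspidal representation $\Pi$ of $\GL_{2n}$ has a $d$-generic member exactly when
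$$
L(\tfrac12,\Pi\otimes\chi_d)\neq0 .
$$
Hence the local-global principle for this orbit, and the sharpness of the bound proposed in \cite{J14} for these packets, depend on the existence of a nonvanishing quadratic twist. Jiang and Zhang (\cite{JZ20}) make a similar connection for unitary groups.

For $n=1$, such a twist exists whenever the root number allows it, by Waldspurger (\cite{W91}). For general $n$ this is a well-known open problem. Even if all Dirichlet characters are admitted, the theorems for an arbitrary cusp form that we know of stop at $\GL_3$ (\cite{L05}) and $\GL_4$ (\cite{RY23}). The $p$-adic results in higher rank, such as \cite{DJR20}, concern cohomological representations.

In this paper, we prove Waldspurger's theorem in every rank for almost all $\Pi$. In Section 2, we define the family $\CF_q$ of symplectic Maass cusp forms on $\GL_{2n}$ of level $q$, where $q$ is supported on a fixed set of primes and one further local component is a fixed supercuspidal representation. Each $\Pi$ is weighted by $1/L(1,\Pi,\Sym^2)$ and a positive archimedean cutoff. Our main results are in Section 5. Outside a subset of $\CF_q$ of density $O(q^{-1/(400n^2)})$, the following statements hold.
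\begin{enumerate}
\item Every system of square classes at the ramified places that gives root number $+1$ contains at least $q^{1/(10n)}$ fundamental discriminants $d$ with $L(\frac12,\Pi\otimes\chi_d)\ne0$ (Theorem \ref{twist}).
\item Every locally generic $\pi$ in the packet of $\Pi$ is globally generic, and the rational regular orbit may be prescribed at the ramified places, subject only to the local conditions (Theorem \ref{main}).
\end{enumerate}
Neither the Ramanujan conjecture nor a Riemann hypothesis is assumed. We do not prove these statements for every $\Pi$, and we do not remove the harmonic weight. Remark \ref{last} records what follows for the unweighted count.

The proof rests on Theorem \ref{orth}, which says that the Dirichlet coefficients $a_\Pi(m)$ and $a_\Pi(m')$ are orthonormal over $\CF_q$ for $mm'\le q^{2n+1/2}$. The conductors are $O(q^{2n})$, and the excess leaves room for an average over $d$. We obtain the relation by computing the Shalika period of a Poincar\'e series in two ways. The local integrals and the Euler factorization are prepared in Section 3, and the comparison is made in Section 4.

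A relative trace formula pairing Whittaker coefficients with linear periods on $\GL_{2n}$ was studied by Mao and Rallis (\cite{MR10}). The idea of eliminating geometric terms through divisibility at the level is used for the Kuznetsov formula by Assing and Blomer (\cite{AB24}). The harmonic weight is the one in the formula of Lapid and Mao for Whittaker coefficients on $\Mp_{2n}$ (\cite{LM17}), although we do not use that formula.

\section{Fourier Coefficients for Metaplectic Groups}

Let $\BA$ be the ring of adeles of $\BQ$, and let $\psi$ be the standard character of $\BQ\backslash\BA$. For $d\in\BQ^*$, put $\psi_d(x)=\psi(dx)$, and let $\chi_d$ be the quadratic character attached to $d$. Throughout, $N=2n$ and $G=\GL_N$.

The Fourier coefficients on $\Mp_{2n}(\BA)$ attached to $[2n]$ in \cite[Section 2]{JL15} are the Whittaker coefficients, one for each square class $d$. We call a representation {\it $d$-generic} if the corresponding coefficient is nonzero on it, and use the same term locally for Whittaker functionals. The label $d$ is normalized as in \cite{GS12}, so that the $\psi_d$-theta lift of a generic tempered representation of split $\SO_{2n+1}$ is $d$-generic. As in \cite{JL15}, $\mathfrak n^m(\pi)$ is the set of maximal partitions supporting a Fourier coefficient of $\pi$.

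A cuspidal representation $\Pi$ of $\PGL_N(\BA)$ is {\it symplectic} if its partial exterior square $L$-function has a pole at $s=1$. Such a $\Pi$ is self-dual. Let $\CA(\Pi)$ be the set of irreducible genuine discrete automorphic representations of $\Mp_{2n}(\BA)$ whose weak lift with respect to $\psi$ is $\Pi$. We recall the following results, which are used only in Theorem \ref{main}.

\begin{thm}\label{known}
Let $\Pi$ be symplectic and $d\in\BQ^*$. Use $\psi_d$ to parameterize genuine local representations by $L$-parameters and characters $\eta_v$ of their component groups.
\begin{enumerate}
\item {\rm(\cite{GI18})} The members of $\CA(\Pi)$ occur with multiplicity one. They are the $\otimes_v\pi_v$ such that $\pi_v$ has the $L$-parameter of $\Pi_v\otimes\chi_{d,v}$ and $\prod_v\eta_v(-1)=\epsilon(\frac12,\Pi\otimes\chi_d)$.
\item {\rm(\cite{GS12}, \cite{At17})} If $v$ is finite and such a $\pi_v$ is $d$-generic, then $\eta_v$ is trivial.
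\item {\rm(\cite{F95}, \cite{GRS11})} The set $\CA(\Pi)$ has a cuspidal $d$-generic member if and only if $L(\frac12,\Pi\otimes\chi_d)\ne0$.
\end{enumerate}
\end{thm}

Next, we define the level. Let $Z$, $U$ and $P$ be the center, the upper unipotent subgroup and the mirabolic subgroup of $G$, and put $\psi_U(u)=\psi(\sum_i u_{i,i+1})$. Right translation is denoted by $R$. For a prime power $t=p^k$ with $k\ge1$, let $J_t$ consist of all $g\in G(\BQ_p)$ such that
\begin{equation}\label{J}
g_{ij}\in t^{i-j}\BZ_p\quad(i<j),\qquad g_{ij}-\delta_{ij}\in t^{i-j+1}\BZ_p\quad(i\ge j).
\end{equation}
This is the conjugate by $\diag(t,t^2,\dots,t^N)$ of the group of integral matrices that are upper unipotent modulo $t$. It has the character $\theta(g)=\psi_p(\sum_i g_{i,i+1})$. Also $J_t=(J_t\cap U)J_t^-$, where $J_t^-$ is its lower triangular part.

A nonzero $(J_t,\theta)$-eigenvector is called a {\it vector of level $t$}. These are a variant of Howe's vectors. Let $F_t$ be the function on $G(\BQ_p)$ supported on $UJ_t^-$ and given there by $F_t(uj)=\psi_U(u)$.

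\begin{lem}\label{howe}
In the Whittaker model of an irreducible generic representation of $G(\BQ_p)$, a vector of level $t$ exists for all large $t$. When it exists, it is unique up to a scalar, and it may be normalized to agree with $F_t$ on $P$.
\end{lem}

\begin{proof}
Take $W$ with $W(1)=1$. It is fixed by $J_t^-$ for large $t$. Its average against $\theta^{-1}$ over $J_t$ is then an average over $J_t\cap U$, and still has the value $1$ at the identity. This gives existence.

Now let $W$ have level $t$, and suppose that $W(g)\neq0$ with $g\in\GL_m$, $1\le m<N$. Right translation by $1+\sum_{i\le m}x_iE_{i,m+1}$, with $x_i\in t^{i-m-1}\BZ_p$, shows that $g_{mi}-\delta_{mi}\in t^{m-i+1}\BZ_p$. Hence $g\in U\cdot\GL_{m-1}\cdot(J_t^-\cap P)$. By descending induction on $m$, we get $W=W(1)F_t$ on $P$. A Whittaker function is determined by its restriction to $P$ (\cite{B84}), and the lemma follows.
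\end{proof}

From now on, we fix a nonempty finite set $\Sigma$ of primes and a prime $\ell\notin\Sigma$, and put $S=\Sigma\cup\{\ell\}$. We also fix a supercuspidal representation $\rho$ of $\PGL_N(\BQ_\ell)$ such that $L(s,\rho,\wedge^2)$ has a pole at $s=0$. A {\it level} is an integer $q=\prod_{p\in\Sigma}q_p$, where $q_p>1$ is a power of $p$. Let $\CF_q$ be the set of symplectic $\Pi$ such that
\begin{enumerate}
\item[(a)] $\Pi_p$ has a vector of level $q_p$ for $p\in\Sigma$, and $\Pi_\ell\cong\rho$;
\item[(b)] $\Pi_v$ is spherical at every other place, including $v=\infty$.
\end{enumerate}
By Lemma \ref{howe}, every symplectic $\Pi$ satisfying $\Pi_\ell\cong\rho$ and (b) lies in $\CF_q$ once all $q_p$ are large.

We write $L^S$ for Euler products over the finite primes outside $S$. Put
$$
L^S(s,\Pi)=\sum_m a_\Pi(m)m^{-s},\qquad L_\infty(s,\Pi)=\prod_{i=1}^N\Gamma_\BR(s+\nu_i),\qquad \nu_\Pi=(\nu_i).
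$$
The $a_\Pi(m)$ are real. By \cite{LRS99} and \cite{MS04}, every pole of a local standard $L$-factor of a unitary cuspidal representation of $G(\BA)$ satisfies
\begin{equation}\label{LRS}
\re s\le\tfrac12-2\vartheta,\qquad \vartheta=\frac1{2(N^2+1)}.
\end{equation}
A generic representation with a vector fixed by the principal congruence subgroup of level $p^k$ has conductor exponent at most $Nk$ (\cite{MY22}). Therefore, for fixed $d$ and $\Pi\in\CF_q$, the arithmetic conductor satisfies
\begin{equation}\label{cond}
C(\Pi\otimes\chi_d)\ll_d q^N .
\end{equation}

For a large real number $\sigma$, define the weight
\begin{equation}\label{weight}
w_\sigma(\Pi)=\frac{L_\infty(\sigma,\Pi)^{N+1}}{L_\infty(1,\Pi,\Sym^2)\,L^S(1,\Pi,\Sym^2)} .
\end{equation}
This number is positive. The gamma factors are positive because $\{\nu_i\}$ is stable under complex conjugation. The functions $L^S(s,\Pi,\wedge^2)$ and $L^S(s,\Pi,\Sym^2)$ are holomorphic for real $s>1$ (\cite{JS90}, \cite{BG92}, \cite{T15}), and their product $L^S(s,\Pi\times\Pi)$ has no zero there. So both are positive for $s>1$. Finally, the first of them and the product both have a simple pole at $s=1$.

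We denote by $\BP_q$ the probability measure on $\CF_q$ proportional to $w_\sigma$, and by $\BE_q$ its expectation. Theorem \ref{orth} shows that these are defined for large $q$. Implied constants may depend on $n$, $S$, $\rho$ and $\sigma$. The letter $A$ denotes a constant depending {\it only on $n$}, which may change from line to line.

\section{Certain Properties of Shalika Periods}

Let $\iota(g_1,g_2)\in G$ act by $g_1\in\GL_n$ on the odd coordinates and by $g_2\in\GL_n$ on the even coordinates. For $X\in\Mat_n$, put $u(X)=1+\sum X_{ij}E_{2i-1,2j}$. The Shalika subgroup and its character are
$$
\CS=\{u(X)\iota(g,g)\},\qquad \psi_\CS(u(X)\iota(g,g))=\psi(\tr X).
$$
Note that $\CS$ is the centralizer of $e_0=\sum_iE_{2i-1,2i}$. Let $U_n\subset\GL_n$ be the upper unipotent group. Write $\Mat_n=\fb\oplus\mathfrak n^-$, the sum of the upper triangular and strictly lower triangular matrices. Then $\CS\cap U$ consists of the elements with $X\in\fb$ and $g\in U_n$, and $\psi_\CS=\psi_U$ on it.

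For an automorphic function $\varphi$ on $\PGL_N(\BA)$, put
$$
\Sh(\varphi)=\int_{Z(\BA)\CS(\BQ)\backslash\CS(\BA)}\varphi(x)\psi_\CS^{-1}(x)\,dx .
$$
The domain has finite volume. By \cite{JS90}, $\Sh$ is nonzero on a cuspidal $\Pi$ if and only if $\Pi$ is symplectic.

\subsection{Local integrals}
For a function $f$ on $\PGL_N(\BQ_v)$ that transforms on the left by $\psi_U$, define
$$
I_v(f)=\int_{Z(\CS\cap U)\backslash\CS}f(x)\psi_\CS^{-1}(x)\,dx .
$$
This functional is nonzero on the Whittaker model of $\rho$. Indeed, by \cite{KR12} some Jacquet--Shalika integral of $\rho$ has a pole at $s=0$. Since the Whittaker functions $W$ are compactly supported modulo $ZU$, the pole comes from the center, and the residue is a multiple of $I_\ell(W)$.

For a Whittaker function $W$ on $G(\BQ_p)$ whose restriction to $P$ is compactly supported modulo $U$, and a large integer $M$, define
\begin{equation}\label{beta}
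\beta_p(W)=\iiint W(\iota(g_1,g_2)u(X))\,\psi(-\tr X)\left|\frac{\det g_1}{\det g_2}\right|^{\sigma-\frac12}dX\,dg_1\,dg_2 .
\end{equation}
Here $X\in p^{-M}\Mat_n(\BZ_p)$, $g_1\in U_n\backslash\GL_n$ and $g_2\in U_{n-1}\backslash\GL_{n-1}$.

\begin{lem}\label{ram}
Let $f_t$ be the function supported on $ZUJ_t^-$ and given there by $f_t(zuj)=\psi_U(u)$. Suppose that $W=F_t$ on $P$ and that $p^M\geq t^N$. There is a number $\omega_t$, with $t^{-A}\ll\omega_t\ll1$, such that
$$
I_p(f_t)\asymp t^{1-n^2}\omega_t,\qquad \beta_p(W)\asymp\omega_t .
$$
Both integrals are positive, and the second does not depend on the choice of $W$.
\end{lem}

\begin{proof}
Let $\CB$ be the group of lower triangular $b\in\GL_n$ with $b_{ij}-\delta_{ij}\in t^{2(i-j)+1}\BZ_p$, and put $\CB'=\CB\cap\GL_{n-1}$. Let $\Lambda\subset\mathfrak n^-$ be the lattice given by $Y_{ij}\in t^{2(i-j)}\BZ_p$. Put $\omega_t=\vol(\CB')\vol(\Lambda)$.

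We claim that $F_t(u(Y)\iota(g_1,g_2))$ vanishes unless $g_1,g_2\in U_n\CB$, and that
\begin{equation}\label{supp}
F_t(u(Y)\iota(b_1,b_2))=\psi(\tr Y)\,1_{\fb+\Lambda}(Y)\qquad(b_1,b_2\in\CB).
\end{equation}
The elements $u(Y)\iota(g_1,g_2)$ form a parabolic subgroup. If one of them is the product of an element of $U$ and a lower triangular matrix, then both factors lie in this subgroup. To see this, conjugate by the diagonal cocharacter that contracts $u(\Mat_n)$. The principal minors do not change, so both factors have limits. The factorization therefore has the form
$$
u(Y_1)\iota(u_1,u_2)\cdot u(Y_2)\iota(b_1,b_2),
$$
with $Y_1\in\fb$, $Y_2\in\mathfrak n^-$, $u_i\in U_n$ and $b_i$ lower triangular. By \eqref{J}, the second factor lies in $J_t^-$ exactly when $b_i\in\CB$ and $Y_2\in\Lambda$. This proves the claim.

It follows that $I_p(f_t)\asymp\vol(\Lambda)\vol(\CB/\text{scalars})$. The off-diagonal entries in the last row of $\CB$ have total volume $t^{-(3+5+\dots+(2n-1))}=t^{1-n^2}$. This gives the first estimate.

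In \eqref{beta}, the argument of $W$ lies in $P$, and we may take $g_1=b_1\in\CB$ and $g_2=b_2\in\CB'$. Put $Y=b_1Xb_2^{-1}$. By \eqref{supp}, the inner integral is
$$
\int_{(\fb\cap p^{-M}\Mat_n(\BZ_p))\oplus\Lambda}\psi\big(\tr(Y(1-b_2b_1^{-1}))\big)\,dY .
$$
Since $1-b_2b_1^{-1}$ is lower triangular, this equals $p^{Mn(n+1)/2}\vol(\Lambda)$ if $b_1\equiv b_2\bmod p^M$, and zero otherwise. For each $b_2$, the set of such $b_1$ has volume $\asymp p^{-Mn(n+1)/2}$. The second estimate follows.
\end{proof}

Let $\delta_N$ be the modulus character of the Borel subgroup of $\GL_N$. For a dominant $\lambda\in\BZ^N$, let $f_\lambda$ be the function supported on $ZUp^\lambda G(\BZ_p)$ with $f_\lambda(zup^\lambda k)=\psi_U(u)\delta_N^{1/2}(p^\lambda)$.

\begin{lem}\label{unram}
\begin{enumerate}
\item $I_p(f_\lambda)=1$ if $\lambda_{2i-1}=\lambda_{2i}$ for all $i$, and $I_p(f_\lambda)=0$ otherwise.
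\item There is a smooth right $\mathrm O(N)$-invariant $f$, compactly supported modulo $ZU$, such that $I_\infty(f)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
We follow the unramified computation of \cite{JS90}. If $f$ is right invariant under the maximal compact subgroup, then
$$
I_v(f)=\iint f(\iota(a,a)u(X))\,\delta_n^{-2}(a)\,dX\,da ,
$$
where $X\in\mathfrak n^-$ and $a$ is diagonal modulo scalars. Let $y$ be the torus part of the Iwasawa decomposition of $u(X)$. Then $|y_k\cdots y_N|$ is the norm of the exterior product of rows $k,\dots,N$ of $u(X)$.

The even rows are standard basis vectors. Each odd row has an entry $1$ in a column in which all lower rows vanish. Hence $|y_{2i-1}|\ge1\ge|y_{2i}|$. Moreover, each entry of $X$ is, up to sign, a coordinate of one of these exterior products, and another coordinate of that product is $1$.

At a finite place, the integrand vanishes unless $\iota(a,a)y$ is dominant. This forces all $|y_k|=1$, so $X$ is integral. Since $\delta_N^{1/2}(\iota(a,a))=\delta_n^2(a)$, we get (1).

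At the real place, let $f$ be a nonnegative bump function on the torus, supported close to the center. Then $y$ is close to $1$, $X$ is small, and $a$ is close to a scalar. So the integrand has argument close to zero, and (2) follows.
\end{proof}

\subsection{An Euler factorization}
For $g\in\GL_n(\BR)$, put $\Sh(\varphi,g)=\Sh(R(\iota(g,1))\varphi)$. Differentiating $\varphi$ along $u(X)$ multiplies this by $\pm2\pi i\tr(gX)$. Hence, for every $B$,
\begin{equation}\label{decay}
|\Sh(\varphi,g)|\ll_B(1+\|g\|)^{-B}\max_D\|R(D)\varphi\|_\infty ,
\end{equation}
where $D$ runs over a finite subset of the enveloping algebra. For large $\sigma$, we may thus define
$$
\CM(\varphi)=\int_{\GL_n(\BR)}\Sh(\varphi,g)\,|\det g|^{\sigma-\frac12}\,dg .
$$
The purpose of this Mellin transform is to produce a positive archimedean factor.

Fix $W_\ell$ in the Whittaker model of $\rho$ such that $I_\ell(W_\ell)\ne0$ and $\beta_\ell(W_\ell)\neq0$. To find it, choose $W_1$ equal to $F_\ell$ on $P$, which is possible by the theory of the Kirillov model, and choose $W_2$ with $I_\ell(W_2)\ne0$. Take $M$ large for both. By Lemma \ref{ram}, a general linear combination of $W_1$ and $W_2$ has the required properties.

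Let $\Pi$ be any cuspidal representation of $\PGL_N(\BA)$ satisfying (a) and (b). Let $\varphi_\Pi\in\Pi$ have Whittaker function $\prod_vW_v$, where $W_\ell$ is as above, $W_p$ is the normalized vector of level $q_p$ for $p\in\Sigma$, and $W_p$ is spherical with $W_p(1)=1$ for $p\notin S$. At the real place, we take the completed spherical Whittaker function $W_{\nu_\Pi}$ of \cite{St01} and \cite{St02}. Put $\|W_p\|^2=\int_{U\backslash P}|W_p|^2$.

\begin{prop}\label{euler}
If $\Pi$ is not symplectic, then $\CM(\varphi_\Pi)=0$. If $\Pi\in\CF_q$, then
$$
\frac{\CM(\varphi_\Pi)}{\|\varphi_\Pi\|^2}=c\,\frac{L_\infty(\sigma,\Pi)}{L_\infty(1,\Pi,\Sym^2)L^S(1,\Pi,\Sym^2)}\prod_{p\in S}\frac{\beta_p(W_p)}{\|W_p\|^2},
$$
where $c\ne0$ is independent of $q$ and $\Pi$.
\end{prop}

\begin{proof}
In this proof, $\doteq$ denotes equality up to a nonzero constant independent of $q$ and $\Pi$. Let $\CL(\varphi)$ be the integral of $\varphi(\iota(g_1,g_2))|\det g_1/\det g_2|^{\sigma-1/2}$ over the automorphic quotient of $\GL_n\times\GL_n$ modulo $Z(\BA)$. By \cite[Proposition 2.3]{FJ93}, for a cusp form $\varphi$,
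\begin{equation}\label{FJ}
\CL(\varphi)=\int_{\GL_n(\BA)}\Sh(R(\iota(g,1))\varphi)\,|\det g|^{\sigma-\frac12}\,dg .
\end{equation}
This converges absolutely for $\sigma>n+\frac12$, by \eqref{decay} and because the finite part of $g$ has bounded denominators on the support. If $\varphi\in\Pi$ is spherical at $p$, then integration over $\GL_n(\BQ_p)$ multiplies $\Sh(\varphi)$ by $L(\sigma,\Pi_p)$ (\cite[Proposition 3.2]{FJ93}).

Let $\varphi'$ be obtained from $\varphi_\Pi$ by applying, at each $p\in S$, the operator
$$
\int_{p^{-M}\Mat_n(\BZ_p)}\psi(-\tr X)R(u(X))\,dX .
$$
Here $M=M_p$ is so large that $\iota(1+p^M\Mat_n(\BZ_p),1)$ fixes $W_p$. In \eqref{FJ}, this operator restricts $g_p$ to $1+p^M\Mat_n(\BZ_p)$. The product of the volumes of this group and of $p^{-M}\Mat_n(\BZ_p)$ is independent of $M$. Therefore
\begin{equation}\label{L1}
\CL(\varphi')\doteq L^S(\sigma,\Pi)\,\CM(\varphi_\Pi).
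\end{equation}

Next, insert the mirabolic Eisenstein series $E(g_2,\Phi,s)$ of $\GL_n$ into the integral defining $\CL(\varphi')$. By \cite{BF90}, the result unfolds to the product over all $v$ of
$$
\int_{(U_n\backslash\GL_n)^2}W'_v(\iota(g_1,g_2))\,\Phi_v(\mathbf e_ng_2)\,|\det g_1|^{\sigma-\frac12}|\det g_2|^{\frac12+s-\sigma}\,dg_1\,dg_2 ,
$$
where $\mathbf e_n=(0,\dots,0,1)$. For spherical data this integral is $L(\sigma,\Pi_v)L(s,\Pi_v,\wedge^2)$. This is proved in \cite{BF90} at finite places, and in \cite[Theorem 3.3]{St01} at the real place.

For $p\in S$, let $\Phi_p$ be the characteristic function of a sufficiently small neighborhood of $\mathbf e_n$, divided by its volume. Then $g_2$ may be restricted to $\GL_{n-1}$. The local integral is entire in $s$, and its value at $s=1$ is $\doteq\beta_p(W_p)$. The residue of the Eisenstein series at $s=1$ is $\doteq\widehat\Phi(0)$. Hence
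\begin{equation}\label{L2}
\CL(\varphi')\doteq L_\infty(\sigma,\Pi)L^S(\sigma,\Pi)\,L_\infty(1,\Pi,\wedge^2)\Res_{s=1}L^S(s,\Pi,\wedge^2)\prod_{p\in S}\beta_p(W_p).
\end{equation}

Finally, the Rankin--Selberg integral (\cite{JS81}) and its evaluation at the real place (\cite[Theorem 1.1]{St02}) give
$$
\|\varphi_\Pi\|^2\doteq L_\infty(1,\Pi\times\widetilde\Pi)\Res_{s=1}L^S(s,\Pi\times\widetilde\Pi)\prod_{p\in S}\|W_p\|^2 .
$$
Combining this with \eqref{L1} and \eqref{L2} proves the proposition.
\end{proof}

\section{Poincar\'e Series and an Orthogonality Relation}

\begin{thm}\label{orth}
There is $\sigma_0=\sigma_0(n)$ such that the following hold for fixed $\sigma\ge\sigma_0$ and all large levels $q$.
\begin{enumerate}
\item $\sum_{\Pi\in\CF_q}w_\sigma(\Pi)\asymp q^{n^2+n}$.
\item If $m$ and $m'$ are prime to $S$ and $mm'\le q^{N+1/2}$, then
$$
\BE_q\big(a_\Pi(m)a_\Pi(m')\big)=\delta_{m,m'}+O(q^{-N}).
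$$
\item $\BP_q(\|\nu_\Pi\|>T)\ll T^{-1}$ for $T\ge1$.
\end{enumerate}
\end{thm}

\begin{proof}
We reduce the proof to Lemma \ref{orbit} below, in four steps.

\smallskip
{\it Step 1: the Poincar\'e series.} Define $f=\prod_vf_v$ as follows. Put $f_\ell=W_\ell$. For $p\in\Sigma$, let $f_p$ be the function $f_{q_p}$ of Lemma \ref{ram}. For $p\notin S$ with $p^a\,\|\,m$ and $p^b\,\|\,m'$, put
$$
f_p=\sum_{0\le i\le\min(a,b)}f_{(a+b-i,\,i,\,0,\dots,0)} .
$$
For $y=\diag(y_1,\dots,y_N)$ with positive entries and $y_N=1$, put
$$
f_\infty(zuyk)=\psi_U(u)W_0(y)(\det y)^\sigma ,
$$
where $W_0$ is the spherical Whittaker function with parameter $\nu=0$. Let
$$
\CP_f(x)=\sum_{\gamma\in Z(\BQ)U(\BQ)\backslash G(\BQ)}f(\gamma x).
$$

Put $\alpha_i=y_i/y_{i+1}$ and $H(y)=\prod_i\max(\alpha_i,\alpha_i^{-1})$. Every right derivative of $W_0$ is $\ll_B H(y)^A\prod_i(1+\alpha_i)^{-B}$ for all $B$. Hence every right derivative of $f_\infty$ is $\ll H(y)^{A-\sigma}$. Using a smooth partition of unity, write $f=\sum_Yf^{(Y)}$, where $Y\geq1$ runs over powers of $2$ and $H(y)\asymp Y$ on the support of $f^{(Y)}$.

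That support lies in $Z(\BA)U(\BQ)\Omega$, where $\Omega$ is a compact set of matrices which, together with their inverses, have real entries and a common denominator bounded by $O((qY)^A)$. If $\gamma x$ and $\gamma'x$ lie in $Z(\BA)\Omega$, then $\gamma'\gamma^{-1}$ is one of $O((qY)^A)$ elements of $\PGL_N(\BQ)$. Thus, for each $D$ in the enveloping algebra,
\begin{equation}\label{sup}
\sup_x\sum_\gamma|R(D)f^{(Y)}(\gamma x)|\ll_Dq^AY^{A-\sigma}.
\end{equation}
In particular, $\CP_f$ and all its derivatives are bounded when $\sigma$ is large.

\smallskip
{\it Step 2: the spectral side.} The map $f_\ell\mapsto\CP_f$ is $G(\BQ_\ell)$-equivariant on the Whittaker model of the supercuspidal representation $\rho$. So $\CP_f$ is cuspidal. By Schur's lemma and Lemma \ref{howe},
\begin{equation}\label{exp}
\CP_f=\sum_\Pi\frac{\langle\CP_f,\varphi_\Pi\rangle}{\|\varphi_\Pi\|^2}\varphi_\Pi ,
\end{equation}
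where $\Pi$ runs over the cuspidal representations satisfying (a) and (b). The series converges in all Sobolev norms. As its terms are cuspidal, it converges uniformly with all derivatives. By \eqref{decay}, we may apply $\CM$ term by term.

Unfolding gives $\langle\CP_f,\varphi_\Pi\rangle=\prod_v\int_{ZU\backslash G}f_v\overline{W_v}$. Suppose that $\Pi\in\CF_q$. By Shintani's formula and Pieri's rule, the primes outside $S$ contribute $a_\Pi(m)a_\Pi(m')$. By \cite[Theorem 1.1]{St02}, the real place contributes a nonzero constant times $L_\infty(\sigma,\Pi)^N$. The prime $\ell$ contributes a nonzero constant. For $p\in\Sigma$ and $t=q_p$, the contribution divided by $\|W_p\|^2$ is
$$
\frac{\vol(ZU\backslash ZUJ_t^-)}{\vol(U\backslash U(J_t^-\cap P))}\asymp t^{-(2+3+\dots+N)}=t^{1-2n^2-n}.
$$
Put $\omega(q)=\prod_{p\in\Sigma}\omega_{q_p}$. Proposition \ref{euler} and Lemma \ref{ram} now give
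\begin{equation}\label{spec}
\CM(\CP_f)=\kappa_q\sum_{\Pi\in\CF_q}w_\sigma(\Pi)a_\Pi(m)a_\Pi(m'),\qquad|\kappa_q|\asymp q^{1-2n^2-n}\omega(q),
\end{equation}
with $\kappa_q$ independent of $m$ and $m'$.

\smallskip
{\it Step 3: the geometric side.} We split $\Sh(\CP_f,g)$ according to the double coset of $\gamma$ in $U(\BQ)\backslash G(\BQ)/\CS(\BQ)$. The contribution of $\gamma$ vanishes unless
\begin{equation}\label{rel}
\psi_U(x)=\psi_\CS(\gamma^{-1}x\gamma)\quad\text{for all }x\in U(\BA)\cap\gamma\CS(\BA)\gamma^{-1}.
\end{equation}
By Lemmas \ref{ram} and \ref{unram}, the identity contributes
\begin{equation}\label{id}
\delta_{m,m'}\,v_q\,I_\infty(R(\iota(g,1))f_\infty),\qquad v_q=\prod_{p\in S}I_p(f_p),\quad|v_q|\asymp q^{1-n^2}\omega(q).
\end{equation}

Let $\gamma$ represent another double coset satisfying \eqref{rel}, and put $e=\gamma e_0\gamma^{-1}$. Let $\Delta_k$ be the minor formed from the last $k$ rows and the first $k$ columns. It is invariant under conjugation by $U$. By Lemma \ref{orbit}, $\Delta_k(e)\in\BQ^*$ for some $1\le k\le n$.

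Suppose that $f^{(Y)}(\gamma x\iota(g,1))\ne0$ for some $x\in\CS(\BA)$. Since $e=(\gamma x)e_0(\gamma x)^{-1}$, we can bound $\Delta_k(e)$ at every place.

For $p\in\Sigma$ and $t=q_p$, we have $\Delta_k(e)=\Delta_k(je_0j^{-1})$ with $j\in J_t$. Write $j=\tau j_0\tau^{-1}$, where $\tau=\diag(t,\dots,t^N)$ and $j_0$ is integral and upper unipotent modulo $t$. We have $\tau^{-1}e_0\tau=te_0$, and $j_0e_0j_0^{-1}$ is upper triangular modulo $t$. So the $(a,b)$-entry of $je_0j^{-1}$ lies in $t^{a-b+2}\BZ_p$ whenever $a>b$. It follows that
$$
|\Delta_k(e)|_p\le t^{-k(N-k+2)}\le t^{-(N+1)}.
$$
The supports of the remaining $f_v$ give
$$
\prod_{p\notin S}|\Delta_k(e)|_p\le mm',\qquad|\Delta_k(e)|_\ell\ll1,\qquad|\Delta_k(e)|_\infty\ll(Y\|g^{-1}\|)^k .
$$
By the product formula,
\begin{equation}\label{prod}
1\ll mm'q^{-N-1}(Y\|g^{-1}\|)^k\le q^{-1/2}(Y\|g^{-1}\|)^k .
\end{equation}

Put $Y_0=q^{1/(5n)}$. For large $q$, \eqref{prod} is impossible if $Y\le Y_0$ and $\|g^{-1}\|\le Y_0$. So in this range only the identity contributes.

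Outside this range, we bound the whole period and the identity term separately. Both are $(\CS(\BA),\psi_\CS)$-equivariant functionals of $f$. By \eqref{sup} and the argument for \eqref{decay}, the value of each on $f^{(Y)}$ is $\ll_Bq^AY^{A-\sigma}(1+\|g\|)^{-B}$. We use $|\det g|\le\|g\|^{n-1}\|g^{-1}\|^{-1}$, integrate over $g$ and sum over $Y$. The result is
\begin{equation}\label{geom}
\CM(\CP_f)=\delta_{m,m'}\,c_\sigma v_q+O(q^AY_0^{A-\sigma}),
\end{equation}
where $c_\sigma$ is an archimedean integral independent of $q$, $m$ and $m'$.

\smallskip
{\it Step 4: the comparison.} Since $|\kappa_q|\gg q^{-A}$, we may choose $\sigma_0$ such that \eqref{spec} and \eqref{geom} imply
\begin{equation}\label{comp}
\sum_{\Pi\in\CF_q}w_\sigma(\Pi)a_\Pi(m)a_\Pi(m')=\delta_{m,m'}\,c_\sigma\frac{v_q}{\kappa_q}+O(q^{-N}),\qquad\left|\frac{v_q}{\kappa_q}\right|\asymp q^{n^2+n}.
\end{equation}

We claim that $c_\sigma\ne0$. Replace $f_\infty$ by the function of Lemma \ref{unram}(2), and take $m=m'=1$ and $g=1$. For large $q$, \eqref{id} and \eqref{prod} show that $\Sh(\CP_f)\ne0$. So some $\Pi_0$ in \eqref{exp} has a nonzero Shalika period, and is symplectic. By Lemma \ref{howe}, this same $\Pi_0$ lies in $\CF_q$ for arbitrarily large $q$. For these $q$ and $m=m'=1$, the left side of \eqref{comp} is at least $w_\sigma(\Pi_0)>0$. This proves the claim, and hence (1) and (2).

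Finally,
$$
\frac{w_{\sigma+2}(\Pi)}{w_\sigma(\Pi)}=\prod_i\Big(\frac{\sigma+\nu_i}{2\pi}\Big)^{N+1}\gg1+\|\nu_\Pi\| .
$$
Applying (1) to both $\sigma$ and $\sigma+2$ gives $\BE_q\|\nu_\Pi\|\ll1$, and (3) follows.
\end{proof}

We now supply the lemma. The normal form in its proof is the known description of Borel orbits of square-zero matrices by oriented link patterns (\cite{BR12}).

\begin{lem}\label{orbit}
Let $\gamma\in G(\BQ)$ satisfy \eqref{rel}, and put $e=\gamma e_0\gamma^{-1}$. Then either $\gamma\in U(\BQ)\CS(\BQ)$, or $\Delta_k(e)\ne0$ for some $1\le k\le n$.
\end{lem}

\begin{proof}
We may conjugate $e$ by $U(\BQ)$. By the Bruhat decomposition, we may assume that $\ker e=\mathrm{im}\,e$ is a coordinate subspace. Then $e$ is given by an invertible $n\times n$ block, on which we can still act by $U_n\times U_n$. A second Bruhat decomposition gives
$$
e=\sum_{i=1}^nc_iE_{a_i,b_i},\qquad c_i\in\BQ^*,\qquad\{a_1,b_1,\dots,a_n,b_n\}=\{1,\dots,N\}.
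$$
We may then take $\gamma$ to be a monomial matrix.

If $a_i<b_j$, the elements $1+xE_{a_i,b_j}$ lie in $U$ and commute with $e$. On them, the right side of \eqref{rel} is $\psi(\delta_{ij}x/c_i)$. Hence:
\begin{enumerate}
\item[(i)] if $a_i<b_j$, then $b_j=a_i+1$ if and only if $i=j$.
\end{enumerate}
If $a_i<a_j$ and $b_i<b_j$, the elements $1+x(c_iE_{a_i,a_j}+c_jE_{b_i,b_j})$ lie in $U$ and commute with $e$. On them, the right side of \eqref{rel} is trivial. Hence:
\begin{enumerate}
\item[(ii)] if $a_i<a_j$ and $b_i<b_j$, then $a_j=a_i+1$ if and only if $b_j=b_i+1$.
\end{enumerate}
Call $i$ {\it short} if $b_i=a_i+1$, and {\it long} if $b_i<a_i$. By (i), every index is of one of these two kinds.

Let $i$ be long with $a_i<N$. By (i), $a_i+1=a_j$ for some $j$. If $j$ were short, then $b_j=a_i+2>b_i+1$, contrary to (ii). So $j$ is long.

Similarly, let $i$ be long with $b_i>1$. By (i), $b_i-1=b_j$ for some $j$. If $j$ were short, then (ii) would give $a_i=a_j+1=b_j$, which is impossible. So $j$ is long.

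Therefore, if there are $k$ long indices, their $a_i$ fill the last $k$ positions and their $b_i$ fill the first $k$ positions. If $k\ge1$, then $\Delta_k(e)\ne0$. If $k=0$, the pairs $(a_i,b_i)$ are $(1,2),\dots,(N-1,N)$, and \eqref{rel} forces all $c_i=1$. In that case $e=e_0$ and $\gamma\in\CS(\BQ)$.
\end{proof}

\section{Quadratic Twists and the Local-Global Principle}

Theorem \ref{orth}(2) gives the following large sieve inequality. For $X\le q^{n+1/4}$ and complex numbers $b(m)$ supported on integers prime to $S$,
\begin{equation}\label{LS}
\BE_q\Big|\sum_{m\le X}b(m)a_\Pi(m)\Big|^2\ll\sum_{m\le X}|b(m)|^2 .
\end{equation}
We will apply it to an average of twisted central values. A plain average over quadratic characters retains all square $m$, and we have no lower bound for the resulting main term. We therefore insert sieve weights that remove the small squares other than $1$.

\begin{lem}\label{sieve}
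Fix a multiple $Q$ of $8$. Let $z$ be large and $D\ge z^{40}$. Let $\CR$ be the set of squarefree $r\equiv1\bmod Q$ with $D<r\le2D$. There are real numbers $c(r)$, with $|c(r)|\le z^2$, such that the sums
$$
b_u(m)=\frac1{|\CR|}\sum_{r\in\CR}c(r)\Big(\frac mr\Big)\Big(\frac rD\Big)^{nu}\qquad(0\le\re u\le1)
$$
satisfy $b_0(1)=1+O(z^{-1})$ and
$$
\sum_{\substack{1<m\le X\\(m,Q)=1}}\frac{|b_u(m)|^2}m\ll_\varepsilon(1+|u|)^2(XD)^\varepsilon z^{-1}.
$$
\end{lem}

\begin{proof}
Put
$$
c(r)=\sum_{\substack{h\le z\\(h,Q)=1}}\mu^2(h)\prod_{p\mid h}\big((p+1)1_{p\mid r}-1\big).
$$
The term indexed by $h$ has absolute value at most $h$, so $|c(r)|\le z^2$.

The number of squarefree integers up to $x$ in any residue class is $x$ times their density, plus $O(\sqrt x)$. Among squarefree integers, conditions at distinct primes are independent, and $p\mid r$ has probability $1/(p+1)$. Thus the factor $(p+1)1_{p\mid r}-1$ has mean zero, and its product with $1_{p\nmid r}$ has mean $-p/(p+1)$.

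For $(m,Q)=1$ we have $(\frac mr)=(\frac rm)$. So the mean of $c(r)(\frac mr)$ over squarefree $r\equiv1\bmod Q$ is
$$
b(m)=1_{m=\square}\prod_{p\mid m}\frac p{p+1}\sum_{h\mid m,\ h\le z}\mu(h).
$$
Split the term indexed by $h$ into classes modulo $Qhm$ and use partial summation. This gives
$$
b_u(m)=b(m)\int_1^2x^{nu}dx+O\big((1+|u|)z^3mD^{-1/2}\big).
$$
For $m\le z^{10}$, the error is $O((1+|u|)z^{-7})$. We have $b(1)=1$, $b(k^2)=0$ for $1<k\le z$, and $b(k^2)\ll k^\varepsilon$ in general. This proves the assertion on $b_0(1)$ and treats the range $m\le z^{10}$.

For larger $m$, we use Heath-Brown's quadratic large sieve (\cite{HB95}). With both sums over odd squarefree integers, it states that
$$
\sum_{m\le M}\Big|\sum_{r\le2D}\xi_r\Big(\frac mr\Big)\Big|^2\ll(MD)^\varepsilon(M+D)\sum_r|\xi_r|^2 .
$$
Write $m=k^2m_0$ with $m_0$ squarefree, and absorb the condition $(k,r)=1$ into $\xi_r$. Summing over $k$, we obtain
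$$
\sum_{\substack{M<m\le2M\\(m,Q)=1}}\frac{|b_u(m)|^2}m\ll(MD)^\varepsilon z^4\big(D^{-1}+M^{-1/2}\big).
$$
The sum over dyadic $M\ge z^{10}$ completes the proof.
\end{proof}

By a {\it local datum} we mean an element $\ul d=(d_v)$ of the finite set $\prod_{v\in S\cup\{\infty\}}\BQ_v^*/(\BQ_v^*)^2$. We write $d\in\ul d$ if $d\in\BQ^*$ has these square classes. For $\Pi\in\CF_q$ and $p\notin S$, the root number of $\Pi_p\otimes\chi_{d,p}$ is $\chi_{d,p}(-1)^n$. By the product formula, $\epsilon(\frac12,\Pi\otimes\chi_d)$ is therefore the same for all $d\in\ul d$. We denote it by $\epsilon(\Pi,\ul d)$. If it is $-1$, all the corresponding central values vanish.

\begin{thm}\label{twist}
Let $n\geq1$, and fix $S$, $\rho$ and $\sigma\ge\sigma_0$. For every large level $q$, there is a subset $\CE_q\subset\CF_q$ with
$$
\BP_q(\CE_q)\ll q^{-1/(400n^2)}
$$
that has the following property. Let $\Pi\in\CF_q\smallsetminus\CE_q$, and let $\ul d$ be any local datum with $\epsilon(\Pi,\ul d)=1$. Then
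$$
L(\tfrac12,\Pi\otimes\chi_d)\ne0
$$
for at least $q^{1/(10n)}$ fundamental discriminants $d\in\ul d$ with $|d|\ll q^{1/(8n)}$.
\end{thm}

\begin{proof}
It is enough to treat one local datum $\ul d$. Fix a fundamental discriminant $d_0\in\ul d$, and put $Q=8|d_0|\prod_{p\in S}p$. We apply Lemma \ref{sieve} with
$$
z=q^{1/(320n^2)},\qquad D=z^{40n}=q^{1/(8n)},\qquad X=q^{n+1/5}.
$$
For $r\in\CR$, the number $d_0r$ is a fundamental discriminant in $\ul d$. By Theorem \ref{orth}(3), after discarding a set of measure $O(z^{-1})$, we may assume that $\|\nu_\Pi\|\le z$. We also assume that $\epsilon(\Pi,\ul d)=1$.

Put $\Pi'=\Pi\otimes\chi_{d_0}$ and $a'(m)=a_\Pi(m)\chi_{d_0}(m)$. Put
$$
\gamma(s)=C(\Pi')^{s/2}\prod_{v\mid Q\infty}L(s,\Pi'_v).
$$
Let $L_r$ be the value at $\frac12$ of $L(s,\Pi'\otimes\chi_r)$ with the factors at $v\mid Q\infty$ removed. By \eqref{LRS}, it vanishes exactly when the complete central value does.

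The character $\chi_r$ is trivial at all $v\mid Q\infty$, and $\Pi'\otimes\chi_r$ has conductor $C(\Pi')r^N$ and root number $1$. The approximate functional equation therefore reads
\begin{equation}\label{afe}
L_r=2\sum_{(m,Q)=1}\frac{a'(m)}{\sqrt m}\Big(\frac mr\Big)V\Big(\frac m{r^n}\Big),
\end{equation}
where
$$
V(x)=\frac1{2\pi i}\int_{(2)}\frac{\gamma(\frac12+u)}{\gamma(\frac12)}x^{-u}e^{u^2}\frac{du}u .
$$
By \eqref{LRS}, \eqref{cond} and Stirling's formula, for fixed $\re u\ge-\vartheta$,
\begin{equation}\label{gam}
\frac{\gamma(\frac12+u)}{\gamma(\frac12)}\ll(qz)^{n\max(\re u,0)}e^{O(|u|)} .
\end{equation}
We have $(qzD)^n\le q^{n+1/7}$. Moving the contour to the right shows that the terms $m>X$ in \eqref{afe} contribute $O(q^{-1})$. Moving it to $\re u=-\vartheta$, and using $n\vartheta\ge1/(10n)$, gives
$$
V(r^{-n})=1+O(D^{-n\vartheta})=1+O(z^{-4}).
$$

We now average \eqref{afe} against $c(r)$. For the terms $1<m\le X$ we use the line $\re u=\varepsilon$. By Lemma \ref{sieve} and \eqref{gam},
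\begin{equation}\label{first}
\frac1{|\CR|}\sum_{r\in\CR}c(r)L_r=2+O(z^{-1})+O\big(q^{A\varepsilon}E(\Pi)\big),
\end{equation}
where
$$
E(\Pi)=\int_{(\varepsilon)}\Big|\sum_{\substack{1<m\le X\\(m,Q)=1}}\frac{a'(m)b_u(m)}{m^{1/2+u}}\Big|\,e^{-|u|^2/2}\,|du| .
$$
The expression $E(\Pi)$ is defined on all of $\CF_q$, and depends on $\Pi$ only through the $a_\Pi(m)$. By the Cauchy--Schwarz inequality, \eqref{LS} and Lemma \ref{sieve},
$$
\BE_q\big(E(\Pi)^2\big)\ll q^{A\varepsilon}z^{-1}.
$$
Hence, outside a set of measure $O(q^{A\varepsilon}z^{-1})$, the left side of \eqref{first} has absolute value at least $1$.

The same use of \eqref{afe}, \eqref{gam} and \eqref{LS} for a single $r$ shows that the integral of $|L_r|^2$ over the $\Pi$ under consideration is $O(q^{A\varepsilon})$. So, outside another set of measure $O(q^{A\varepsilon}z^{-1})$,
$$
\frac1{|\CR|}\sum_{r\in\CR}|L_r|^2\le z .
$$
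For the remaining $\Pi$, the Cauchy--Schwarz inequality gives
$$
1\le\frac{\#\{r\in\CR:L_r\ne0\}}{|\CR|}\cdot z^4\cdot z .
$$
Since $|\CR|z^{-5}\gg q^{7/(64n)}$, there are at least $q^{1/(10n)}$ such $r$ when $q$ is large. Taking $\varepsilon$ small gives the bound for $\BP_q(\CE_q)$.
\end{proof}

We can now prove the local-global principle for the regular orbit.

\begin{thm}\label{main}
Let $\Pi\in\CF_q\smallsetminus\CE_q$ and $\pi\in\CA(\Pi)$. For a local datum $\ul d$, the following are equivalent:
\begin{enumerate}
\item $\pi_v$ is $d_v$-generic for every $v\in S$;
\item $\pi$ is $d$-generic for some $d\in\ul d$;
\item $\pi$ is $d$-generic for at least $q^{1/(10n)}$ square classes $d\in\ul d$.
\end{enumerate}
In particular, $\mathfrak n^m(\pi)=\{[2n]\}$ if and only if every local component of $\pi$ is generic.
\end{thm}

\begin{proof}
Clearly (3) implies (2), and (2) implies (1). Assume (1), and let $d\in\ul d$. Let $\eta_v$ be the character attached to $\pi_v$ with respect to $\psi_d$.

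For $v\in S$, the character $\eta_v$ is trivial by Theorem \ref{known}(2). At every other place, including the real place, the parameter of $\Pi_v\otimes\chi_{d,v}$ is a sum of characters. Its centralizer in $\Sp_{2n}(\mathbb C)$ is a product of general linear and symplectic groups, so it is connected and $\eta_v$ is again trivial. Since $\pi$ is automorphic, Theorem \ref{known}(1) gives $\epsilon(\Pi,\ul d)=1$.

Let $d$ be any of the discriminants provided by Theorem \ref{twist}. By Theorem \ref{known}(3), there is a $d$-generic $\pi'\in\CA(\Pi)$. The preceding argument shows that, with respect to $\psi_d$, all local characters of both $\pi$ and $\pi'$ are trivial. Hence $\pi\cong\pi'$, and $\pi=\pi'$ by multiplicity one. This proves (3).
\end{proof}

\begin{rmk}\label{last}
Put $\delta=1/(400n^2)$. By Theorems \ref{orth}(1) and \ref{twist}, and by \eqref{LRS}, for fixed $T$ we have the unweighted bound
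$$
\#\big\{\Pi\in\CE_q:\ \|\nu_\Pi\|\le T,\ L^S(1,\Pi,\Sym^2)\le q^{\delta/2}\big\}\ll_Tq^{n^2+n-\delta/2}.
$$
The condition on $L^S(1,\Pi,\Sym^2)$ is expected to hold for all these $\Pi$ when $q$ is large, but we cannot prove this for Maass forms. The argument also gives no information about a form $\Pi$ chosen in advance.
\end{rmk}

\end{document}
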